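\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Smoothness and Sard's theorem for the singular set]{Smoothness and Sard's theorem for the singular set of mean curvature flow}
\author{Claude}
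\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the points where a mean curvature flow in $\RR^{n+1}$ has a singularity modeled on $\RR^k\times\Sp^{n-k}$ all lie in one $C^\infty$ embedded $k$-dimensional submanifold of space-time. No exceptional set is removed. Colding and Minicozzi obtained Lipschitz and $C^1$ submanifolds, and Sun, Wang and Xue obtained $C^{2,\alpha}$ submanifolds after removing a lower dimensional set.

We also prove that the times at which these singularities occur form a set of Hausdorff dimension zero. In particular, a mean convex flow in any dimension is smooth at almost every time, and each connected component of its singular set occurs at a single time.
\end{abstract}

\maketitle

\section{Introduction}

The singular set of a solution to a nonlinear PDE does not come with an equation of its own. Its regularity is usually gained one derivative at a time, from finer and finer expansions of the solution. In this paper we show that the cylindrical singularities of mean curvature flow do satisfy a system of smooth equations, and we read off the structure of the singular set from that system.

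By a mean curvature flow (MCF) we mean a unit-regular integral Brakke flow $M_t$, $t\geq0$, of hypersurfaces in $\RR^{n+1}$ with finite entropy. Unit-regular means that the flow is smooth in a space-time neighborhood of each point of Gaussian density one. Every closed embedded hypersurface is the initial value of such a flow; see \cite{W4}. For $0\leq k\leq n-1$, let
\[
 \cZ_k\subset\RR^{n+1}\times\RR
\]
be the set of points where some tangent flow is a shrinking $\RR^k\times\Sp^{n-k}$ of multiplicity one. The flow has \emph{only cylindrical singularities} if its singular set $\cS$ is the union of the $\cZ_k$. This is the case whenever the initial hypersurface is mean convex, \cite{W2}, \cite{W3}, \cite{W5}.

The main theorem of Colding and Minicozzi in \cite{CM2} places the singular set of such a flow in finitely many compact Lipschitz submanifolds of dimension at most $n-1$, up to a set of dimension at most $n-2$. Our main result replaces Lipschitz by $C^\infty$, and does so for every stratum:

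\begin{Thm}\label{t:main}
Suppose that a MCF in $\RR^{n+1}$ starts at a closed smooth embedded hypersurface and has only cylindrical singularities. Then $\cS\subset\Gamma_0\cup\dots\cup\Gamma_{n-1}$, where:
\begin{itemize}
\item $\Gamma_k$ is a $C^\infty$ embedded $k$-dimensional submanifold of $\RR^{n+1}\times\RR$ containing all of $\cZ_k$.
\item $\Gamma_{n-1}$ is compact, possibly with boundary.
\end{itemize}
\end{Thm}

Smoothness refers to the usual smooth structure on space-time. Near each point of $\cZ_k$, the manifold $\Gamma_k$ is a graph over a $k$-plane in space. On the singular points this graph is also Lipschitz for the parabolic distance, by \cite{CM2}. The $\Gamma_k$ may be disconnected, and for $k<n-1$ we do not claim that they are closed.

The second result is a Sard theorem for the time function on $\cS$:

\begin{Thm}\label{t:times}
For a flow as in Theorem \ref{t:main}, in any dimension:
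\begin{enumerate}
\item[(A)] The set of singular times has Hausdorff dimension zero. In particular, the flow is smooth on an open set of times of full measure.
\item[(B)] Time is constant on each connected subset of $\cS$.
\end{enumerate}
\end{Thm}

Smoothness at almost every time and (B) were proven in \cite{CM2} for $n=2,3$, and for $2$- and $3$-convex flows.

Both theorems come from a statement that makes no assumption on the other singularities of the flow. To give its sharpest form, recall the normal form of Sun and Xue, \cite{SX}; see also \cite{SWX} and \cite{Sz2}. Let $p\in\cZ_k$ with $k\geq1$, and write the rescaled flow at $p$ as the graph of $u(\cdot,\tau)$ over its limiting cylinder. Then there are an integer $j\in\{0,\dots,k\}$ and orthonormal coordinates $y$ on the axis so that
\begin{equation}\label{e:normal}
 \tau\,u(\cdot,\tau)\to\frac{\sqrt{2(n-k)}}{4}\sum_{i=1}^{j}(y_i^2-2)\quad\text{in }L^2_{loc}\text{ as }\tau\to\infty\,.
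\end{equation}
We call $j$ the \emph{rank} of $p$.

\begin{Thm}\label{t:general}
For any MCF in $\RR^{n+1}$ and any $1\leq k\leq n-1$:
\begin{enumerate}
\item $\cZ_k$ is contained in a $C^\infty$ embedded $k$-dimensional submanifold of space-time.
\item The projection of $\cZ_k$ to the time axis has Hausdorff dimension zero.
\item Near a point of rank $j$, all of $\cZ_k$ is contained in a $C^\infty$ embedded submanifold of dimension $k-j$.
\end{enumerate}
\end{Thm}

We record three consequences.

\begin{Cor}\label{c:convex}
Theorems \ref{t:main} and \ref{t:times} hold for the flow of any closed smooth embedded mean convex hypersurface. The critical values of its arrival time form a set of Hausdorff dimension zero.
\end{Cor}

The classical Sard theorem would require the arrival time to be $C^{n+1}$, whereas in general it is not even $C^2$. By \cite{CM4}, when it is $C^2$ the singular set is a closed $k$-dimensional $C^1$ submanifold contained in some $\cZ_k$. The next corollary shows that this submanifold is smooth.

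\begin{Cor}\label{c:manifold}
Any connected $k$-dimensional topological manifold without boundary contained in $\cZ_k$ is a $C^\infty$ submanifold of a time-slice.
\end{Cor}

For surfaces the singularities need not be cylindrical:

\begin{Cor}\label{c:surfaces}
If all tangent flows of a MCF in $\RR^3$ are smooth embedded shrinkers of multiplicity one, then its singular times have Hausdorff dimension zero.
\end{Cor}

By Bamler and Kleiner, \cite{BK}, this hypothesis holds for the outermost and innermost flows of every closed embedded surface.

\subsection{Some ingredients in the proof}

A point $q$ belongs to $\cZ_k$ when the rescaled flow centered at $q$ converges to a cylinder. In finite dimensional dynamics, the orbits that stay near a fixed point lie in a center-stable manifold, which has as many derivatives as we like. The cylinder has $n+2$ unstable directions. This suggests that $\cZ_k$ should satisfy $n+2$ smooth equations $\Phi(q)=0$, and Theorem \ref{t:Phi} says that it does. Moving $q$ in time, or away from the axis, excites an unstable mode. Therefore the kernel of $d\Phi$ is horizontal and lies in the axis. The implicit function theorem and Sard's theorem then give our results.

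The difficulty is that only a compact piece of the flow is close to the cylinder. We cut off the rest and keep the resulting error as a forcing term that depends on $q$. At rescaled time $\tau$, each derivative of this term in $q$ costs a factor exponential in $\tau$. On the other hand, an error at distance $R$ from the origin is discounted by a Gaussian in $R$. All derivatives can be controlled once $R^2/\tau\to\infty$, and in Section \ref{s:necks} we show that the necks are this long, uniformly in $q$.

The axis varies with $q$. To put all of these necks in one chart, Section \ref{s:support} describes them by the support functions of their cross-sections. In Section \ref{s:linear} we invert the linearized equation on an algebra of slowly growing functions. In Section \ref{s:singular} we use this to construct the Taylor series of $\Phi$ at each singular point and to verify Whitney's conditions. We never need the asymptotic expansion of the flow beyond its first term.

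\subsection{Comparison with prior work}

White showed that the singular set of a mean convex flow has parabolic dimension at most $n-1$, \cite{W2}. The Lipschitz submanifolds of \cite{CM2} can be taken to be $C^1$; see \cite{CM4}. The strongest earlier result that we know of is due to Sun, Wang and Xue, \cite{SWX}. They prove that the points of rank zero in $\cZ_k$ lie locally in a $C^{2,\alpha}$ submanifold for $\alpha<\min\{1,\frac2{n-k}\}$, and that the times of these points have dimension at most
\[
 \frac{k}{3+\min\{1,\frac2{n-k}\}}\,.
\]
For the points of positive rank, they prove that the parabolic dimension is at most $k-1$. Their limit on regularity comes from the spherical modes in the expansion of the flow. Their bound on the times is $\frac14$ in $\RR^3$, and it gives no information once $k\geq4$. Theorem \ref{t:general} gives $C^\infty$ and dimension zero, for all $n$, $k$ and all ranks.

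Daniels-Holgate, Hershkovits and Sz\'ekelyhidi, \cite{DHS}, show that a flow with only cylindrical singularities can be perturbed to have finitely many singular points. Our results concern every flow, with no perturbation. We do not settle the conjecture in \cite{CM2} that $\cS$ has finitely many components; see \cite{Ze} for a conditional result. By Theorem \ref{t:times}, that conjecture would imply that there are finitely many singular times in every dimension.

Several of our tools have a history. Section \ref{s:necks} is a uniform version of known asymptotics. The ODE for the quadratic modes, and the device of moving the center to reach distance $\sqrt\tau$, come from the semilinear heat equation, \cite{V}, \cite{FL}, as does the cubic weight, \cite{BrK}. For MCF, see \cite{SX}, \cite{SWX}, \cite{BL}, and the quantitative normal form in \cite{Sz2}. We include proofs since we need a longer neck with constants independent of the singular point. Sections \ref{s:linear} and \ref{s:singular} adapt the Lyapunov--Perron method with a scale of weights; cf.\ \cite{VG}. Whitney's extension theorem is applied to singular sets in \cite{FS}, \cite{FZ} and \cite{SWX}, and smooth defining functions are combined with Sard's theorem for the thin Stefan problem in \cite{CCT}. For $C^2$ regularity of blowup sets of the semilinear heat equation, see \cite{Za}.

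\section{Long necks}\label{s:necks}

In this section we show that the rescaled flow at a cylindrical singularity contains a neck much longer than $\sqrt\tau$, uniformly for nearby singularities of the same type.

\subsection{Graphs over cylinders}

Fix $1\leq k\leq n-1$, and set $m=n-k$ and $\rho=\sqrt{2m}$. The rescaled flow centered at a point $q=(X_q,t_q)$, singular or not, is
\[
 \Sigma^q_\tau=e^{\tau/2}\,(M_{t_q-e^{-\tau}}-X_q)\,.
\]
We write $\Sigma_s$ for any such flow with its time parameter shifted.

For a $k$-plane $V$ through $0$, let $\cC_V$ be the set of points at distance $\rho$ from $V$. We write $|V-V'|$ for the distance between the orthogonal projections to two planes. Choose orthonormal coordinates $(x,y)\in\RR^{m+1}\times\RR^k$ with $V=\{x=0\}$. The graph over $\cC_V$ of a function $u(\theta,y)$, with $\theta$ in the unit sphere $\Sp^m$, is the set of points $((\rho+u)\theta,y)$. We use $D$ for derivatives in $y$, $\nabla_\theta$ for derivatives on $\Sp^m$, and $\nabla$ for both. Put $\jb y=(1+|y|^2)^{1/2}$ and $\Omega_R=\{|x|<R,\ |y|<R\}$.

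For small $\delta>0$, a time-slice $\Sigma$ is \emph{$\delta$-close to $\cC_V$} if, with $R=\delta^{-1/4}$, the set $\Sigma\cap\Omega_R$ consists of regular points of multiplicity one and is the graph over $\{|y|<R\}$ of a function with
\[
 |u|+|\nabla u|\leq\delta\,\jb y^3\,.
\]
This condition becomes weaker as $\delta$ increases. We will use two known facts.

\begin{enumerate}
\item[(U)] \emph{Uniqueness of blowups} (\cite{CM1} and section 3 of \cite{CM2}). For each $q\in\cZ_k$, the flow $\Sigma^q_\tau$ converges smoothly on compact sets to a cylinder $\cC_{V_q}$. Given $p\in\cZ_k$ and $\delta>0$, there is a $\tau_1$ so that $\Sigma^q_\tau$ is $\delta$-close to $\cC_{V_q}$ for all $\tau\geq\tau_1$ and all $q\in\cZ_k$ in a neighborhood of $p$.
\item[(P)] \emph{Pseudolocality} (\cite{INS} and \cite{EH}; cf.\ proposition 10 in \cite{Sz1}). Given $T$, $l$ and $\eps>0$, there are $R$ and $\delta>0$ with the following property. If $\Sigma_0\cap\Omega_R$ is a regular multiplicity one graph with $C^1$ norm at most $\delta$, then for $0\leq s\leq T$ the set $\Sigma_s\cap\Omega_{1/\eps}$ is such a graph with $C^1$ norm at most $\eps$. For $\frac12\leq s\leq T$, its $C^l$ norm is at most $\eps$.
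\end{enumerate}
Since $\Sigma_s-e^{s/2}z$ is again a rescaled flow, (P) can be applied about any $z\in V$. Until we fix a singular point, constants depend only on $n$ and the entropy bound.

With $r=\rho+u$, the equation for a graphical rescaled flow is
\begin{equation}\label{e:graph}
 u_s=a^{\alpha\beta}\nabla_{\alpha\beta}u-\frac12\,y\cdot Du-\frac{|\nabla_\theta u|^2}{r^3(1+|Du|^2+r^{-2}|\nabla_\theta u|^2)}+\frac r2-\frac mr\,,
\end{equation}
where $a^{\alpha\beta}$ is the inverse of the induced metric $dy^2+r^2d\theta^2+du^2$. The linear and quadratic parts of the right side are
\begin{align*}
 Lu&=\Delta_yu-\tfrac12\,y\cdot Du+\rho^{-2}\Delta_\theta u+u\,,\\
 Q(u)&=-\rho^{-3}\left(m\,u^2+2u\,\Delta_\theta u+|\nabla_\theta u|^2\right).
\end{align*}
Let $\|\cdot\|$ be the $L^2$ norm for the probability measure proportional to $e^{-|y|^2/4}d\theta\,dy$. The operator $L$ is self-adjoint, with eigenvalues $1-\frac i2-\frac{j(j+m-1)}{2m}$ for integers $i,j\geq0$. In particular:
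\begin{itemize}
\item The positive eigenvalues are $1$, for the constants, and $\frac12$, for the components of $\theta$ and $y$. These functions span a space $E$ of dimension $n+2$.
\item The kernel consists of the functions $a_A+\theta\cdot By$, where $a_A=y\cdot Ay-2\tr A$, the matrix $A$ is symmetric, and $B:\RR^k\to\RR^{m+1}$ is linear.
\item All other eigenvalues are at most $-\frac1n$.
\end{itemize}

\subsection{Short time estimates}

We begin with the effect of changing the axis.

\begin{Lem}\label{l:rotate}
If $\Sigma$ is $\delta$-close to both $\cC_V$ and $\cC_{V'}$, then $|V-V'|\leq C\delta$.

Conversely, let $V=\{x=0\}$ and $V'=\{x=By\}$ with $|B|\leq\delta$, and obtain coordinates for $V'$ by a rotation within $C\delta$ of the identity. If $\Sigma$ is $\delta$-close to one of the two cylinders, then it is $C\delta$-close to both, and the graph functions satisfy
\[
 |u-u'-\theta\cdot By|\leq C\delta^2\jb y^4\,.
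\]
\end{Lem}

\begin{proof}
The first claim holds since the two cylinders are within $C\delta$ of each other on a fixed ball. For the second, the coordinates $(\theta,y)$ and $(\theta',y')$ of a point of $\Sigma$ differ by $O(\delta\jb y)$. Since $|\nabla u|$ is comparable to the angle between the normal and $(\theta,0)$, the hypersurface is a graph over both cylinders with gradient $O(\delta\jb y^3)$. The distance from $((\rho+u)\theta,y)$ to $V'$ is
\[
 \big|(I+BB^T)^{-1/2}((\rho+u)\theta-By)\big|=\rho+u-\theta\cdot By+O(\delta^2\jb y^2)\,.
\]
It also equals $\rho+u'(\theta',y')=\rho+u'(\theta,y)+O(\delta^2\jb y^4)$.
\end{proof}

\begin{Lem}\label{l:short}
Let $T\geq2$, and suppose that $\Sigma_0$ is $\delta$-close to $\cC_V$, with $\delta$ small depending on $T$. Then for $1\leq s\leq T$ and $R=\frac12e^{s/2}\delta^{-1/4}$, the set $\Sigma_s\cap\Omega_R$ is a graph with
\begin{equation}\label{e:short}
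 |u|+|\nabla u|+|\nabla^2u|\leq C\,\delta\,e^s\jb{e^{-s/2}y}^3\,.
\end{equation}
The constant $C$ does not depend on $T$.
\end{Lem}

\begin{proof}
Put $R_0=\delta^{-1/4}$ and $z=e^{-s/2}y$. The initial $C^1$ norm is $O(\delta^{1/4})$. By (P), the flow remains a graph over $\{|z|\leq\frac34R_0\}$ for $0\leq s\leq T$, with norms as small as we wish. Comparison with shrinking spheres excludes other points of the flow from $\Omega_R$. We can view \eqref{e:graph} as a linear equation
\[
 u_s=a^{\alpha\beta}\nabla_{\alpha\beta}u-\tfrac12\,y\cdot Du+b\cdot\nabla_\theta u+c\,u\,,\qquad c=\frac{2\rho+u}{2\rho+2u}\leq1+\frac1T\,.
\]
The function $\psi(z)=\delta\jb z^3+\exp(\jb z-\frac34R_0)$ satisfies $|D_z^2\psi|\leq C\psi$. Since $(\partial_s+\frac12y\cdot D)z=0$ and $D_y^2=e^{-s}D_z^2$, the function
\[
 \exp\left((1+\tfrac1T)\,s+C_1(1-e^{-s})\right)\psi(z)
\]
is a supersolution for a dimensional constant $C_1$. It dominates $|u|$ on the parabolic boundary. On $\{|z|\leq\frac23R_0\}$ the second term of $\psi$ is at most $\delta$, so $|u|\leq C\delta e^s\jb z^3$ there. Interior estimates, on parabolic cylinders of fixed size that move with the drift, give the bounds on the derivatives.
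\end{proof}

The cubic weight makes \eqref{e:short} a contraction for large $y$. As a result, closeness is controlled by an integral over a fixed compact set.

\begin{Lem}\label{l:contract}
There are constants $T_0\geq2$, $R_1$ and $C$ so that if $\Sigma_0$ is $\delta$-close to $\cC_V$ and $\delta$ is small, then $\Sigma_{T_0}$ is $\delta'$-close to $\cC_V$, where
\[
 \delta'=\tfrac12\,\delta+C\,\|u(T_0)\|_{L^2(|y|\leq R_1)}\,.
\]
\end{Lem}

\begin{proof}
For $s=T_0$ and $|y|\geq e^{T_0/2}$, the right side of \eqref{e:short} is at most $Ce^{-T_0/2}\delta\jb y^3$. Fix $T_0$ so that this is at most $\frac12\delta\jb y^3$ and $e^{T_0/2}\geq4$. On $\{|y|\leq e^{T_0/2}\}$, interpolate the $C^1$ norm between the $C^2$ bound \eqref{e:short} and the $L^2$ norm on $\{|y|\leq R_1\}$, where $R_1=e^{T_0/2}+1$.
\end{proof}

Fix a smooth function $\chi:\RR^k\to[0,1]$ with compact support in $\{|y|<2\}$ that equals one on $\{|y|\leq1\}$. Given $\Lambda$, put $\hat u=\chi(y/\Lambda)\,u$. If $\Sigma_{s-1}$ is $\delta$-close to $\cC_V$ and $|\log\delta|\leq\Lambda\leq\frac14\delta^{-1/4}$, then at time $s$
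\begin{equation}\label{e:cut}
 \|(\partial_s-L)\hat u-Q(\hat u)\|\leq C\delta^3\,,\qquad\|Q(\hat u)\|\leq C\delta^2\,.
\end{equation}
Indeed, $u$ and its first two derivatives are $O(\delta\jb y^3)$ by \eqref{e:short}. The errors from the cutoff grow polynomially and are supported in $\{|y|\geq\Lambda\}$, so their norm is $O(e^{-\Lambda^2/10})$.

\subsection{The neutral modes}

The next proposition follows a flow that is $\eps$-close to cylinders for a time much longer than $1/\eps$. The exponents are chosen only for convenience.

\begin{Pro}\label{p:ode}
Let $\eps$ be small. Suppose that, for every $s\geq0$, the slice $\Sigma_s$ is $\eps$-close to some cylinder $\cC_{V_s}$. Then there is a plane $V$ so that:
\begin{enumerate}
\item For $0\leq s\leq\eps^{-1.1}$, we have $|V_s-V|\leq C\eps$, and $\Sigma_s$ is $C\eps$-close to $\cC_V$.
\item For $2\eps^{-0.05}\leq s\leq\frac12\eps^{-1.1}$, the graph function over $\cC_V$, cut off at $\Lambda=|\log\eps|$, satisfies
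\[
 \|\hat u(s)-a_{A(s)}\|\leq C\eps^{1.6}\quad\text{with}\quad-\rho\,\eps^{1.1}\leq A(s)\leq\frac\rho s\,.
\]
\end{enumerate}
\end{Pro}

\begin{proof}
Put $\eta=\eps^{0.9}$ and $\ell=\eps^{-0.05}$. Lemmas \ref{l:rotate} and \ref{l:short} give
\begin{equation}\label{e:speed}
 |V_s-V_{s'}|\leq C\eps\,(1+|s-s'|)\,.
\end{equation}

\emph{Step 1: the ODE.} Suppose that $V$ is a plane and $s_*\in[\ell,\eps^{-1.1}]$ is a time with
\begin{equation}\label{e:boot}
 |V_s-V|\leq\eta\quad\text{for }0\leq s\leq s_*\,.
\end{equation}
By \eqref{e:speed} and Lemma \ref{l:rotate}, $\Sigma_s$ is $C\eta$-close to $\cC_V$ on $[0,s_*+\ell]$. Thus \eqref{e:cut} holds on $[1,s_*+\ell]$ with $\delta=C\eta$. Write
\[
 \hat u=a_{A(s)}+\beta+w\,,\qquad\beta=\theta\cdot B(s)y\,,\qquad w\perp\ker L\,.
\]
Integrate the stable part of $w$ forward from time $1$, and the unstable part backward from time $s_*+\ell$. This gives
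\begin{equation}\label{e:w}
 \|w\|\leq C\eta\,e^{-\ell/n}+C\eta^2\leq C\eta^2\quad\text{on }[\ell,s_*]\,.
\end{equation}
The difference $Q(\hat u)-Q(a_A+\beta)$ is bilinear in $w$ and $\hat u+a_A+\beta$, and it contains only derivatives in $\theta$. Integrating by parts on $\Sp^m$ to remove the derivatives from $w$, we see that its projection to $\ker L$ is $O(\eta^3)$. Since $\Delta_\theta\beta=-m\beta$,
\[
 Q(a_A+\beta)=-\frac{a_A^2}{2\rho}+\frac{m\beta^2-|\nabla_\theta\beta|^2}{\rho^3}\,.
\]
The last term is even in $\theta$ and has mean zero on each sphere, so it is orthogonal to $\ker L$. The projection of $a_A^2$ to $\ker L$ is $8a_{A^2}$. To see this, diagonalize $A$ and use the Hermite expansion $(y^2-2)^2=(y^4-12y^2+12)+8(y^2-2)+8$. Hence
\begin{equation}\label{e:ode}
 A'=-\frac4\rho\,A^2+O(\eps^{2.7})\,,\qquad B'=O(\eps^{2.7})\quad\text{on }[\ell,s_*]\,.
\end{equation}
On $[1,\ell]$ we have $B'=O(\eta^2)$ by \eqref{e:cut}. Therefore
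\begin{equation}\label{e:B}
 |B(s)-B(1)|\leq C\eps^{1.6}\quad\text{on }[1,s_*]\,.
\end{equation}

\emph{Step 2: the choice of $V$.} First take $V=V_1$. Then $|B(1)|\leq C\eps$, and \eqref{e:boot} holds for $s_*=\ell$ by \eqref{e:speed}. Write $V_s=\{x=B_sy\}$. As long as \eqref{e:boot} holds, Lemma \ref{l:rotate} gives $|B(s)-B_s|\leq C(\eps+\eta^2)$. So \eqref{e:B} improves \eqref{e:boot} to $|V_s-V|\leq C\eps$. By \eqref{e:speed} we may then increase $s_*$ by one, and so on until $s_*=\eps^{-1.1}$.

Now replace $V$ by $\{x=B(1)y\}$. This plane satisfies (1), so Step 1 applies to it with $s_*=\eps^{-1.1}$. By Lemma \ref{l:rotate}, the new value of $B(1)$ is $O(\eps^2)$. The first estimate in (2) follows from \eqref{e:w} and \eqref{e:B}.

\emph{Step 3: the bounds on $A$.} Let $\mu(s)$ be the largest or the smallest eigenvalue of $A(s)$. It is Lipschitz, and \eqref{e:ode} gives $(1/\mu)'\geq2/\rho$ almost everywhere on the set where $|\mu|>\eps^{1.3}$. If $\mu(s)>\eps^{1.3}$, then the same holds on $[\ell,s]$, and so $1/\mu(s)\geq2(s-\ell)/\rho\geq s/\rho$. If $\mu(s)<-\eps^{1.3}$, then the same holds on $[s,\eps^{-1.1}]$, and so $1/|\mu(s)|\geq2(\eps^{-1.1}-s)/\rho\geq\eps^{-1.1}/\rho$. If $|\mu(s)|\leq\eps^{1.3}$, both bounds are immediate.
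\end{proof}

From now on we fix $p\in\cZ_k$ and let $S$ be the intersection of $\cZ_k$ with a small ball about $p$. Distances in space-time are Euclidean. Constants may depend on the flow and on $p$, but not on $q\in S$ or on $\tau$.

\begin{Cor}\label{c:rate}
For all $q\in S$ and all large $\tau$, the slice $\Sigma^q_\tau$ is $C/\tau$-close to $\cC_{V_q}$. The map $q\mapsto V_q$ is uniformly continuous on $S$.
\end{Cor}

\begin{proof}
In the setting of Proposition \ref{p:ode}, we have $\|\hat u\|\leq C\eps/K+C\eps^{1.1}$ on $[K/\eps,2K/\eps]$, for any fixed $K$ and small $\eps$. Applying Lemma \ref{l:contract} $i$ times shows that $\Sigma_{2K/\eps}$ is $C(2^{-i}+K^{-1}+\eps^{0.1})\,\eps$-close to $\cC_V$. Fix $i$, $K$ and $\eps_0$ so that this is at most $\eps/2$ for $\eps\leq\eps_0$. The starting time was arbitrary. So if all slices after time $\tau$ are $\eps$-close to cylinders, then all slices after time $\tau+2K/\eps$ are $\eps/2$-close to cylinders.

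Start from (U) with $\delta=\eps_0$ and iterate. For large $\tau$, we find that $\Sigma^q_\tau$ is $C/\tau$-close to some $\cC_{V_\tau}$. Part (1) of the proposition gives $|V_\tau-V_{2\tau}|\leq C/\tau$. Since $V_\tau\to V_q$, summing gives $|V_\tau-V_q|\leq C/\tau$. This proves the first claim.

For any two points with $|q-q'|\leq e^{-2\tau}$, the definition of the rescaled flow gives
\begin{equation}\label{e:nearby}
 \Sigma^{q'}_\tau=e^{(\tau-\tau')/2}\,\Sigma^q_{\tau'}+e^{\tau/2}(X_q-X_{q'})\quad\text{with }|\tau-\tau'|\leq2e^{-\tau}\,.
\end{equation}
If both points are in $S$, it follows that $|V_q-V_{q'}|\leq C/\tau$.
\end{proof}

\subsection{The length of the neck}

We can now prove the main result of this section. Set
\[
 R(\tau)=\tfrac14\,\sqrt\tau\,(\log\tau)^{1/4}\,.
\]
At this distance the neck may be much wider than $\cC_V$. The lower bound on $A$ keeps it from being thinner.

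\begin{Thm}\label{t:neck}
For $q\in S$ and large $\tau$, there is a plane $V$ with $|V-V_q|\leq C/\tau$ and the following property. For each $Y\in V$ with $|Y|\leq4R(\tau)$, there is an $\omega\in[\frac12,\log\tau]$ so that
\[
 \omega^{-1}(\Sigma^q_\tau-Y)\quad\text{is $\tau^{-1/3}$-close to }\cC_V\,.
\]
The graph functions tend to zero in $C^\infty_{loc}$ as $\tau\to\infty$, uniformly in $q$ and $Y$.
\end{Thm}

\begin{proof}
Apply Proposition \ref{p:ode} starting at time $\tau/2$, with $\eps=C/\tau$. We get a plane $V$ so that the flow is $C/\tau$-close to $\cC_V$ on $[\tau/2,\tau]$. At the time $\sigma=\tau-\log\tau$ we have
\begin{equation}\label{e:sigma}
 \|\hat u-a_A\|\leq C\tau^{-1.6}\,,\qquad-C\tau^{-1.1}\leq A\leq C\tau^{-1}\,.
\end{equation}
Translate and dilate the flow so that $q=(0,0)$ and $M_{-1}=\Sigma^q_\sigma$. Then $\Sigma^q_\tau=\sqrt\tau\,M_{-1/\tau}$. Put $z=Y/\sqrt\tau$, so that $|z|^2\leq\sqrt{\log\tau}$, and put $\kappa=1+z\cdot Az/\rho$. Consider the rescaled flow centered at $(z,\kappa^2-1)$, namely
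\[
 \Sigma'_s=\kappa^{-1}e^{s/2}\left(M_{\kappa^2-1-\kappa^2e^{-s}}-z\right).
\]
Let $u'$ be its graph function over $\cC_V$, and let $\hat u'$ be cut off at $\Lambda=\log\tau$.

For $-T_0\leq s\leq0$, the slice $\Sigma'_s$ comes from a slice of $\Sigma^q$ near time $\sigma$ by a dilation by $1+O(|z|^2/\tau)$ and a translation of size $O(|z|)$ along $V$. It is therefore $\tau^{-0.9}$-close to $\cC_V$. At $s=0$,
\[
 u'(\theta,y)=\kappa^{-1}\big(\rho+u(\theta,z+\kappa y)\big)-\rho=u(\theta,z+y)-z\cdot Az+O(\tau^{-1.9}\jb y^4)\,.
\]
The Gaussian mean of $a_A(z+y)$ is exactly $z\cdot Az$. By Cauchy--Schwarz, the Gaussian mean of $|\hat u-a_A|(\theta,z+y)$ is at most $e^{|z|^2/4}\|\hat u-a_A\|$. The cutoffs contribute less than any power of $1/\tau$. Thus the mean of $\hat u'(0)$ has absolute value at most $\tau^{-1.5}$.

We claim that, for a large constant $K$,
\begin{equation}\label{e:grow}
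 \Sigma'_s\ \text{ is $K\tau^{-0.9}e^{s/2}$-close to $\cC_V$ for }-T_0\leq s\leq\log\tau+1\,.
\end{equation}
This holds for $s\leq0$ if $K\geq e^{T_0/2}$. Suppose that it holds up to time $i\geq0$, and let $0\leq s\leq\min\{i+1,\log\tau+1\}$. Then \eqref{e:cut} applies on $[0,s]$. Only the constant mode grows faster than $e^{s/2}$, so Duhamel's formula gives
\[
 \|\hat u'(s)\|\leq\tau^{-1.5}e^s+C\tau^{-0.9}e^{s/2}+CK^2\tau^{-1.8}\,s\,e^s\leq C'\tau^{-0.9}e^{s/2}\,.
\]
Here $C'$ is independent of $K$ once $\tau$ is large, since $e^{s/2}\leq2\sqrt\tau$. Lemma \ref{l:contract}, applied from time $s-T_0$, now gives \eqref{e:grow} at time $s$ if $K$ is large compared with $C'$. The claim follows by induction.

Finally, put $\omega^2=1+\tau(\kappa^2-1)$. By \eqref{e:sigma}, we have $1-o(1)\leq\omega^2\leq C\sqrt{\log\tau}$. Define $s$ by $e^s=\tau\kappa^2/\omega^2$. Then $1\leq s\leq\log\tau+1$ and $\Sigma'_s=\omega^{-1}(\Sigma^q_\tau-Y)$. By \eqref{e:grow}, this slice is $C\tau^{-0.4}$-close to $\cC_V$. The smooth convergence follows from (P), applied from time $s-1$.
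\end{proof}

\section{One equation for all of the necks}\label{s:support}

Fix coordinates with $V_p=\{x=0\}$. A tilted cylinder is not a graph over $\cC_{V_p}$ at large distances, but its cross-sections $\{y=\text{constant}\}$ are convex. In this section we use this to turn the necks into entire solutions of one forced equation.

\subsection{Support functions}

Let $h(\theta,y)$ be a function for which the tensor $\rr=\nabla_\theta^2h+h\,g_{\Sp^m}$ is positive definite. The \emph{tube} with support function $h$ is the hypersurface parametrized by
\[
 X(\theta,y)=(h\,\theta+\nabla_\theta h,\ y)\,.
\]
Its cross-section at $y$ is the strictly convex hypersurface with support function $h(\cdot,y)$. Its unit normal is $\nu=(\theta,-Dh)/W$, where $W^2=1+|Dh|^2$.

Write $h_i=\partial_{y_i}h$. In the directions $\partial_{\theta_a}X$, the metric is $\rr^2$ and the second fundamental form is $\rr/W$. The orthogonal complement of these directions in the tangent space is spanned by the vectors
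\[
 \partial_{y_i}X-(\rr^{-1}\nabla_\theta h_i)^a\,\partial_{\theta_a}X=(h_i\,\theta,e_i)\,.
\]
On these vectors the metric is $\delta_{ij}+h_ih_j$ and the second fundamental form is $(\rr^{-1}(\nabla_\theta h_i,\nabla_\theta h_j)-h_{ij})/W$. So the mean curvature is $H=-\cF(h)/W$, where
\[
 \cF(h)=\Big(\delta_{ij}-\frac{h_ih_j}{W^2}\Big)\Big(h_{ij}-\rr^{-1}(\nabla_\theta h_i,\nabla_\theta h_j)\Big)-\tr\rr^{-1}\,.
\]
The normal velocity of a family of tubes is $h_\tau/W$, and $X\cdot\nu=(h-y\cdot Dh)/W$. Thus MCF is the equation $h_t=\cF(h)$, and rescaled MCF is the equation $\cN(h)=0$, where
\begin{equation}\label{e:N}
 \cN(h)=h_\tau-\cF(h)-\tfrac12(h-y\cdot Dh)=W\left(X_\tau\cdot\nu+H-\tfrac12X\cdot\nu\right).
\end{equation}
At a covector $(\eta,\xi)$, with $\eta$ dual to $\theta$ and $\xi$ dual to $y$, the linearization $\cF'(h)$ has principal symbol
\begin{equation}\label{e:symbol}
 \Big(\delta_{ij}-\frac{h_ih_j}{W^2}\Big)\big(\xi_i-\rr^{-1}(\nabla_\theta h_i,\eta)\big)\big(\xi_j-\rr^{-1}(\nabla_\theta h_j,\eta)\big)+|\rr^{-1}\eta|^2\,.
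\end{equation}
This is positive definite.

For $V=\{x=By\}$, the cylinder $\cC_V$ is the tube with support function
\[
 h_V=\theta\cdot By+\rho\,(1+|B^T\theta|^2)^{1/2}\,,
\]
and $\cF(h_V)=-\rho W/2<0$. Write the linearization of $\cN$ at $h_V$ as $\partial_\tau-L_V$. A variation $w$ of $h_V$ has normal component $w/W$, and the last bracket in \eqref{e:N} vanishes identically on $\cC_V$. Hence the map $w\mapsto(w/W)\circ X^{-1}$ conjugates $L_V$ to the operator $L$ of the cylinder $\cC_V$. In particular, $L_{V_p}=L$.

The positive eigenspaces of $L$ on $\cC_V$ are spanned by the restrictions of affine functions. They correspond to a space $E_V$ of functions of $(\theta,y)$ that depends continuously on $V$, with $E_{V_p}=E$. Let $\Pi$ be the Gaussian orthogonal projection to $E$. We fix a compact neighborhood $\cV$ of $V_p$ on which $|B|\leq\frac1{10}$ and
\begin{equation}\label{e:inject}
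 \Pi:E_V\to E\ \text{ is injective.}
\end{equation}
Shrink $S$ so that $V_q\in\cV$ for all $q\in S$.

\begin{Lem}\label{l:tube}
Let $\tau$ be large, and let $q$ be any point of space-time with $\dist(q,S)<e^{-2\tau}$. Then exactly one component of $\Sigma^q_\tau\cap\{|y|<2R(\tau)\}$ meets $\{|X|<2\rho\}$, and it is a tube over $\{|y|<2R(\tau)\}$. Its support function $h=h_q$ is smooth in $(q,\theta,y,\tau)$ and satisfies
\begin{gather}
 c\leq\rr\leq C\tau\,,\qquad|Dh|+|\nabla_\theta Dh|+|D^2h|\leq C\,,\label{e:bd1}\\
 |\partial_q^\alpha\,\partial_\tau^i\,\nabla^lh|\leq C'\,\tau^{C'}e^{|\alpha|\tau}\,,\qquad C'=C'(\alpha,i,l)\,.\label{e:bd2}
\end{gather}
Its derivative with respect to $q$ in the direction $\mathbf e=(x',y',t')$ is
\begin{equation}\label{e:dq}
 \partial_{\mathbf e}h_q=t'e^\tau\cF(h_q)+e^{\tau/2}\,(y'\cdot Dh_q-x'\cdot\theta)\,.
\end{equation}
For $q\in S$, we have $h_q(\tau)\to h_{V_q}$ in $C^\infty_{loc}$, uniformly in $q$.
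\end{Lem}

\begin{proof}
First let $q\in S$, and let $V=\{x=By\}$ be given by Theorem \ref{t:neck}. For $|y_0|\leq3R(\tau)$, apply that theorem at $Y=(By_0,y_0)$. The planes $\{y=\text{constant}\}$ cut $\cC_V$ transversally in uniformly convex ellipsoids. So the part of $\Sigma^q_\tau$ within distance $\tau^{1/20}$ of $V$ is a tube over $\{|y|\leq3R(\tau)\}$, and
\[
 h(\theta,y_0+\omega y)=\theta\cdot By_0+\omega\,\big(h_V(\theta,y)+o(1)\big)\quad\text{in }C^\infty_{loc}\,.
\]
This gives \eqref{e:bd1} and $|\nabla^lh|\leq C_l\,\tau$. The convergence to $h_{V_q}$ follows from Corollary \ref{c:rate} and (P).

For general $q$, use \eqref{e:nearby} with a nearby point of $S$ to get a tube with the same bounds. The tube consists of regular points, and its description as a component does not depend on that choice. So $h_q$ is well defined and smooth. If $q=(x_q,y_q,t_q)$ and $\bar h$ is the local support function of the unrescaled flow, then
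\[
 h_q(\theta,y,\tau)=e^{\tau/2}\left(\bar h(\theta,\ y_q+e^{-\tau/2}y,\ t_q-e^{-\tau})-x_q\cdot\theta\right).
\]
Differentiating gives \eqref{e:dq}. Repeated use of \eqref{e:dq} and of $\cN(h)=0$ converts derivatives in $q$ and $\tau$ to derivatives in space, and this gives \eqref{e:bd2}.
\end{proof}

\subsection{The forcing term}

Let $\tau_0$ be large; it will be fixed in Section \ref{s:linear}. Let $\chi_0:\RR\to[0,1]$ be smooth, equal to $0$ near $(-\infty,0]$ and equal to $1$ on $[1,\infty)$. For $\tau\geq\tau_0$ and $\dist(q,S)<e^{-2\tau}$, define a function on all of $\Sp^m\times\RR^k$ by
\[
 v_q=\rho+\chi_0(\tau-\tau_0)\,\chi\big(y/R(\tau)\big)\,(h_q-\rho)\,.
\]
Note that $v_q(\tau_0)=\rho$. The tensor $\rr$ of $v_q$ is a convex combination of those of $h_q$ and $\rho$. Also, integrating \eqref{e:bd1} from $y=0$ gives $|h_q|+|\nabla_\theta h_q|\leq C\jb y$. It follows that $v_q$ satisfies \eqref{e:bd1}, with constants independent of $\tau_0$, and that it satisfies \eqref{e:bd2}.

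Let $\cA$ be the space of smooth functions on $\Sp^m\times\RR^k\times[\tau_0,\infty)$ for which
\[
 \|w\|_{l,\gamma}=\sup\ e^{-\gamma(\tau+|y|^2)}\sum_{i+j\leq l}|\partial_\tau^i\nabla^jw|
\]
is finite for every $l$ and \emph{every} $\gamma>0$. A family in $\cA$ is \emph{bounded} if each of these norms is bounded on it. Since $\|ww'\|_{l,2\gamma}\leq C_l\|w\|_{l,\gamma}\|w'\|_{l,\gamma}$, products of bounded families are bounded. The family $\{v_q\}_{q\in S}$ is bounded.

To define $\cN$ on all of $\cA$, replace $\rr^{-1}$ in the formula for $\cF$ by $\psi(\det\rr)\,\rr^{-1}$. Here $\psi$ is smooth, vanishes near $(-\infty,0]$, and equals one on $[(c/2)^m,\infty)$, where $c$ is the constant in \eqref{e:bd1}. This changes nothing near functions that satisfy \eqref{e:bd1}. Now $\cF(v)$ is a smooth function of $(v,\nabla v,\nabla^2v)$, and each of its derivatives grows at most polynomially. So each of these derivatives, evaluated on a bounded family in $\cA$, gives a bounded family.

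Choose a smooth function $\zeta(q,\tau)$ that equals one on a neighborhood of $S\times[\tau_0,\infty)$, vanishes where $\dist(q,S)\geq\frac12e^{-2\tau}$, and satisfies $|\partial_q^\alpha\partial_\tau^i\zeta|\leq C_{\alpha,i}\,e^{2|\alpha|\tau}$. For instance, take a cutoff function of $e^{2\tau}\Delta(q)$, where $\Delta$ is the regularized distance to $\overline S$ from chapter VI of \cite{St}. For \emph{every} $q\in\RR^{n+2}$, set
\[
 f_q=\zeta(q,\tau)\,\cN(v_q)\,,
\]
extended by zero. Then
\begin{equation}\label{e:forced}
 \cN(v_q)=f_q\quad\text{for $(q,\tau)$ in a neighborhood of }S\times[\tau_0,\infty)\,.
\end{equation}
The length of the necks is used in the next lemma.

\begin{Lem}\label{l:force}
For each $\alpha$, the family $\{\partial_q^\alpha f_q\}_{q\in\RR^{n+2}}$ is bounded in $\cA$.
\end{Lem}

\begin{proof}
The function $f_q$ is supported in $\{|y|\leq2R(\tau)\}$. By \eqref{e:bd2}, each of its derivatives in $(q,\theta,y,\tau)$ is at most $Ce^{C\tau}$, where $C$ depends on the order. For $\tau>\tau_0+1$, it vanishes on $\{|y|\leq R(\tau)\}$, since $\cN(h_q)=0$. Finally, $e^{C\tau-\gamma R(\tau)^2}$ is bounded for every $C$ and every $\gamma>0$.
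\end{proof}

\section{The linearized equation}\label{s:linear}

A solution of the linearized equation usually grows at least like $e^{\tau/2}$. We show in this section that exactly one choice of initial value in $E$ removes this growth.

For $q,q'\in S$, define
\[
 \cL_{q,q'}\,w=\int_0^1\cF'\big(v_q+s(v_{q'}-v_q)\big)\,w\,ds+\tfrac12(w-y\cdot Dw)\,,\qquad\cL_q=\cL_{q,q}\,.
\]
Thus $\partial_\tau-\cL_q$ is the linearization of $\cN$ at $v_q$, and
\begin{equation}\label{e:difference}
 (\partial_\tau-\cL_{q,q'})(v_{q'}-v_q)=f_{q'}-f_q\,.
\end{equation}
The bounds \eqref{e:bd1} pass to convex combinations. So, by \eqref{e:symbol}, these operators have the form
\begin{equation}\label{e:class}
 \cL=a^{\alpha\beta}\nabla_{\alpha\beta}+b\cdot\nabla+c-\tfrac12\,y\cdot D\,,\qquad a>0\,,\qquad|a|+|b|+|c|\leq C_0\,,
\end{equation}
with smooth coefficients. The constant $C_0$ does not change when we shrink $S$ or increase $\tau_0$. We say that $\cL$ is \emph{$\eta$-near} $L_V$ on a time interval if their coefficients differ by at most $\eta$ on $\{|y|\leq1/\eta\}$ during that interval.

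\subsection{Weighted estimates}

In this subsection $\cL$ is any operator of the form \eqref{e:class}. Fix $\gamma_0\in(0,\frac1{16})$, small depending on $C_0$, so that
\begin{equation}\label{e:barrier}
 \cL\,e^{\gamma|y|^2}\leq\left(C-\tfrac12\gamma|y|^2\right)e^{\gamma|y|^2}\quad\text{for }0<\gamma\leq2\gamma_0\,.
\end{equation}
At a fixed time, put $|w|_\gamma=\sup e^{-\gamma|y|^2}|w|$. We consider only those solutions of
\[
 (\partial_\tau-\cL)\,w=f
\]
for which $|w(\tau)|_{\gamma_0}$ is locally bounded. The maximum principle holds for them, by \eqref{e:barrier} with $\gamma=2\gamma_0$. The Cauchy problem with smooth data in this class has a unique solution, obtained by exhausting with bounded domains and using the barrier $e^{C\tau+\gamma_0|y|^2}$.

Let $0<\gamma\leq\gamma_0$, and choose $R_\gamma$ so that $\cL e^{\gamma|y|^2}\leq-e^{\gamma|y|^2}$ for $|y|\geq R_\gamma$. Comparison with multiples of $e^{\gamma|y|^2}$, first everywhere and then on $\{|y|\geq R_\gamma\}$, gives
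\begin{align}
 |w(\tau)|_\gamma&\leq e^{C(\tau-\sigma)}\Big(|w(\sigma)|_\gamma+\sup_{[\sigma,\tau]}|f|_\gamma\Big)\quad\text{for }\sigma\leq\tau\,,\label{e:forward}\\
 |w(\tau)|_\gamma&\leq e^{-1}|w(\tau-1)|_\gamma+\sup_{[\tau-1,\tau]}\Big(|f|_\gamma+\sup_{|y|\leq R_\gamma}|w|\Big)\,.\label{e:tight}
\end{align}

\begin{Lem}\label{l:gap}
For $0<\gamma\leq\gamma_0$ there are $\eta_\gamma>0$ and $C_\gamma$ with the following property. If $V\in\cV$ and $\cL$ is $\eta_\gamma$-near $L_V$ on $[\sigma,T]$, then
\[
 \sup_{[\sigma,T]}e^{-\gamma\tau}|w|_\gamma\leq C_\gamma\Big(e^{-\gamma\sigma}|w(\sigma)|_\gamma+\sup_{[\sigma,T]}e^{-\gamma\tau}|f|_\gamma+e^{-\gamma T}\|\Pi w(T)\|\Big)\,.
\]
\end{Lem}

\begin{proof}
If the right side is finite, then so is the left, by \eqref{e:forward}. Suppose that the lemma fails. Then there is a sequence of examples, with $\eta_i\to0$ and $V_i\to V$, for which the left side is one and the bracket tends to zero. After translating time and multiplying $w_i$ by a constant, we can also assume that $0\in[\sigma_i,T_i]$ and $|w_i(0)|_\gamma\geq\frac12$.

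By \eqref{e:forward}, $\sigma_i\to-\infty$. By \eqref{e:tight}, the supremum of $|w_i|$ on $\{|y|\leq R_\gamma\}\times[-1,0]$ is at least $\frac12-e^{-1}-o(1)$. Pass to a subsequence with $T_i\to T\in[0,\infty]$. Interior $W^{2,p}$ estimates hold up to the final time, so the $w_i$ are locally equicontinuous. A further subsequence converges to a nonzero ancient solution of $w_\tau=L_Vw$ with
\[
 |w|\leq e^{\gamma\tau+\gamma|y|^2}\,.
\]
If $T<\infty$, then $\Pi w(T)=0$ by dominated convergence.

Since $\gamma<\frac18$, the function $w/W$ on $\cC_V$ has Gaussian $L^2$ norm at most $Ce^{\gamma\tau}$. Its component along an eigenfunction with eigenvalue $\mu$ is a multiple of $e^{\mu\tau}$. Letting $\tau\to-\infty$ shows that only $\mu=\frac12$ and $\mu=1$ occur, so $w(\tau)\in E_V$. If $T=\infty$, these components vanish too, since $\gamma<\frac12$. If $T<\infty$, they vanish by \eqref{e:inject}. So $w=0$, a contradiction.
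\end{proof}

When the initial value lies in $E$, it is controlled by the other two terms.

\begin{Lem}\label{l:initial}
There are $\eta_*>0$, $s_0$ and $C$ so that if $T\geq\sigma+s_0$, the operator $\cL$ is $\eta_*$-near $L$ on $[\sigma,T]$, and $w(\sigma)\in E$, then
\[
 e^{-\gamma_0\sigma}\|w(\sigma)\|\leq C\Big(\sup_{[\sigma,T]}e^{-\gamma_0\tau}|f|_{\gamma_0}+e^{-\gamma_0T}\|\Pi w(T)\|\Big)\,.
\]
\end{Lem}

\begin{proof}
We may take $\sigma=0$. Let $\lambda=w(0)$, and let $J$ be the bracket. The difference $w-e^{\tau L}\lambda$ has initial value zero and source $f+(\cL-L)e^{\tau L}\lambda$. Since the functions in $E$ grow linearly, we have $|(\cL-L)e^{\tau L}\lambda|_{\gamma_0}\leq C\eta_*e^\tau\|\lambda\|$. Apply \eqref{e:forward} to this difference and Lemma \ref{l:gap} to $w$. For $\eta_*\leq\eta_{\gamma_0}$, we get
\[
 c\,e^{s_0/2}\|\lambda\|\leq|e^{s_0L}\lambda|_{\gamma_0}\leq Ce^{\gamma_0s_0}\big(\|\lambda\|+J\big)+C(s_0)\big(\eta_*\|\lambda\|+J\big)\,.
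\]
Choose $s_0$ large, and then $\eta_*$ small, to absorb the terms with $\|\lambda\|$ on the right.
\end{proof}

\subsection{The inverse}

By Lemma \ref{l:tube} and the continuity of $V_q$, we can shrink $S$ and choose $\tau_0$ so that every $\cL_{q,q'}$ is $\eta_*$-near $L$ on $[\tau_0,\infty)$. We also take $S$ to have diameter at most one. \emph{From here on $S$ and $\tau_0$ are fixed.} They do not depend on $\gamma$, and this is why we will get $C^\infty$ regularity on a fixed neighborhood.

The convergence $h_q\to h_{V_q}$ is uniform, and $V_q$ is uniformly continuous. So for each $\gamma\in(0,\gamma_0]$ there are $d_\gamma>0$ and $\tau_\gamma\geq\tau_0$ such that $\cL_{q,q'}$ is $\eta_\gamma$-near $L_{V_q}$ on $[\tau_\gamma,\infty)$ whenever $|q-q'|\leq d_\gamma$. Set
\[
 \cA_0=\{w\in\cA\,:\,w(\tau_0)\in E\}\,.
\]

\begin{Pro}\label{p:inverse}
If $q,q'\in S$ satisfy $|q-q'|\leq d_\gamma$, then for all $w\in\cA_0$ and all $l$,
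\begin{equation}\label{e:inverse}
 \|w\|_{l,2\gamma}\leq C_{l,\gamma}\,\|(\partial_\tau-\cL_{q,q'})w\|_{2l+1,\gamma}\,.
\end{equation}
Moreover, $\partial_\tau-\cL_q:\cA_0\to\cA$ is a bijection for each $q\in S$. The inverses take bounded families to bounded families, uniformly in $q$.
\end{Pro}

\begin{proof}
Let $f\in\cA$, and let $w$ solve $(\partial_\tau-\cL_{q,q'})w=f$ with $w(\tau_0)\in E$. Use Lemma \ref{l:initial} to bound $w(\tau_0)$, then \eqref{e:forward} up to time $\tau_\gamma$, and then Lemma \ref{l:gap}. For every $T\geq\tau_0+s_0$, this gives
\begin{equation}\label{e:finite}
 \sup_{[\tau_0,T]}e^{-\gamma\tau}|w|_\gamma\leq C_\gamma\left(\|f\|_{0,\gamma}+e^{-\gamma T}\|\Pi w(T)\|\right).
\end{equation}
If $w\in\cA_0$, then the last term tends to zero as $T\to\infty$, and so
\begin{equation}\label{e:C0}
 \|w\|_{0,\gamma}\leq C_\gamma\|f\|_{0,\gamma}\,.
\end{equation}

Next we show that \eqref{e:C0} implies \eqref{e:inverse}. By \eqref{e:symbol} and \eqref{e:bd1}, the leading coefficients satisfy $a\geq c\,\tau^{-2}$. By \eqref{e:bd2}, every derivative of the coefficients is bounded by a polynomial in $\tau+|y|$. At a given point, make $a$ the identity by a linear change of local coordinates, and rescale a parabolic cylinder of radius $(\tau+|y|)^{-N}$ to unit size. For $N$ large depending on $l$, the rescaled equation is uniformly parabolic, with uniform bounds on $2l+1$ derivatives of its coefficients. Apply the Schauder estimates, using near $\tau_0$ that the initial value lies in $E$. Scaling back loses only a power of $\tau+|y|$, and this is absorbed by replacing $\gamma$ with $2\gamma$. This proves \eqref{e:inverse}.

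It remains to prove surjectivity, so let $q'=q$. By \eqref{e:finite} with $f=0$, the linear map $w(\tau_0)\mapsto\Pi w(T)$ from $E$ to itself is injective, and hence onto. Given $f\in\cA$, we can therefore choose $w_T(\tau_0)\in E$ so that the solution $w_T$ has $\Pi w_T(T)=0$. These initial values are bounded by \eqref{e:finite}, so they converge along some sequence $T\to\infty$. By \eqref{e:forward}, the $w_T$ converge to a solution $w$ with $w(\tau_0)\in E$. It satisfies \eqref{e:C0} for every $\gamma$. By the previous paragraph, $w\in\cA_0$.
\end{proof}

\section{The singular set}\label{s:singular}

We now construct the equations for $\cZ_k$ and deduce the results in the introduction.

\subsection{Smooth equations for the singular set}

We use Whitney's extension theorem, \cite{Wh}, in the following form. Suppose that a formal power series centered at $q$ is given for each $q$ in a bounded set $S\subset\RR^{n+2}$, and let $\lambda^N_q$ be its truncation at degree $N$. Suppose that each coefficient is bounded on $S$ and that
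\begin{equation}\label{e:whitney}
 |\partial^\alpha(\lambda^N_q-\lambda^N_{q'})(q)|\leq C_N\,|q-q'|^{N+1-|\alpha|}
\end{equation}
for all $q,q'\in S$, all $N$, and all $|\alpha|\leq N$. Then there is a $C^\infty$ function on $\RR^{n+2}$ with these Taylor series. The set $S$ need not be closed, since the coefficients are Lipschitz and \eqref{e:whitney} passes to the closure.

\begin{Thm}\label{t:Phi}
There is a $C^\infty$ map $\Phi:\RR^{n+2}\to E$ so that:
\begin{enumerate}
\item $\Phi=0$ on $S$.
\item $\ker d\Phi_q\subset V_q\times\{0\}$ for every $q\in S$.
\item If $p$ has rank $j$, then in the coordinates of \eqref{e:normal}, the kernel of $d\Phi_p$ is contained in $\{x=0,\ t=0,\ y_1=\dots=y_j=0\}$.
\end{enumerate}
\end{Thm}

\begin{proof}
\emph{Step 1: Taylor series.} For $q\in S$, we look for functions $w_{q,\alpha}\in\cA_0$ so that
\begin{equation}\label{e:formal}
 \cN\Big(v_q+\sum_{|\alpha|\geq1}w_{q,\alpha}\,\xi^\alpha\Big)=\sum_\alpha\frac{\partial_q^\alpha f_q}{\alpha!}\,\xi^\alpha
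\end{equation}
as formal power series in $\xi\in\RR^{n+2}$. The constant terms agree by \eqref{e:forced}. For $|\alpha|\geq1$, the coefficient of $\xi^\alpha$ on the left is $(\partial_\tau-\cL_q)w_{q,\alpha}$ plus finitely many other terms. Each of these is a higher derivative of $\cF$ at $v_q$ applied to functions $w_{q,\beta}$ with $|\beta|<|\alpha|$. By induction, Lemma \ref{l:force} and Proposition \ref{p:inverse} give unique solutions $w_{q,\alpha}$, and for each $\alpha$ the family $\{w_{q,\alpha}\}_{q\in S}$ is bounded.

Fix $N$ and put
\[
 P_q(z)=v_q+\sum_{1\leq|\alpha|\leq N}w_{q,\alpha}\,(z-q)^\alpha\,,\qquad z\in\RR^{n+2}\,.
\]
We call a family $O(d^i)$ if it is bounded in $\cA$ after division by $d^i$. For $q\in S$ and $|z-q|\leq2$, each $z$-derivative of $\cN(P_q(z))-f_z$ is bounded in $\cA$. Those of order at most $N$ vanish at $z=q$. So Taylor's theorem gives
\begin{equation}\label{e:approx}
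 \cN(P_q(z))-f_z=O(|z-q|^{N+1})\,.
\end{equation}

\emph{Step 2: compatibility.} Let $q,q'\in S$ be distinct, put $d=|q-q'|$, and let $|z-q|\leq d$. We claim that
\begin{equation}\label{e:Y}
 Y:=P_q(z)-P_{q'}(z)=O(d^{N+1})\,.
\end{equation}
Note that $Y$ and $v_q-v_{q'}$ belong to $\cA_0$, since $v_q(\tau_0)=v_{q'}(\tau_0)=\rho$.

First we show that $v_q-v_{q'}=O(d)$. Fix $l$ and $\gamma$. If $d\leq d_\gamma$, then $\|v_q-v_{q'}\|_{l,2\gamma}\leq Cd$ by \eqref{e:difference}, \eqref{e:inverse} and Lemma \ref{l:force}. If $d>d_\gamma$, the same bound holds because $\{v_q\}$ is bounded. It follows that $P_q(z)-v_q$, $P_{q'}(z)-v_q$ and $Y$ are all $O(d)$.

Subtract \eqref{e:approx} for $q'$ from \eqref{e:approx} for $q$. The term $f_z$ cancels, and we get
\[
 (\partial_\tau-\cL_q)Y=\int_0^1\Big(\cF'\big(P_{q'}(z)+sY\big)-\cF'(v_q)\Big)Y\,ds+O(d^{N+1})\,.
\]
The operator inside the integral has coefficients that are $O(d)$. So if $Y=O(d^i)$ with $1\leq i\leq N$, then the right side is $O(d^{i+1})$, and Proposition \ref{p:inverse} gives $Y=O(d^{i+1})$. This proves \eqref{e:Y}.

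Now evaluate at time $\tau_0$. The polynomials
\[
 \lambda_q^N(z)=\sum_{1\leq|\alpha|\leq N}w_{q,\alpha}(\tau_0)\,(z-q)^\alpha
\]
take values in $E$. By \eqref{e:Y}, the polynomial $\lambda^N_q-\lambda^N_{q'}$ is at most $C_Nd^{N+1}$ on the ball of radius $d$ about $q$. All norms on polynomials of degree at most $N$ are equivalent, so scaling gives \eqref{e:whitney}. Let $\Phi$ be a Whitney extension. The series have no constant term, so (1) holds.

\emph{Step 3: the kernel.} Let $q\in S$, and suppose that $d\Phi_q(\mathbf e)=0$, where $\mathbf e=(x',y',t')$. Put $w=\sum_{|\alpha|=1}w_{q,\alpha}\,\mathbf e^\alpha\in\cA$. By \eqref{e:formal},
\[
 (\partial_\tau-\cL_q)\,w=\partial_{\mathbf e}f_q\,,\qquad w(\tau_0)=d\Phi_q(\mathbf e)=0\,.
\]
Differentiating \eqref{e:forced} shows that the actual variation $\partial_{\mathbf e}v_q$ solves the same Cauchy problem. It has compact support on bounded time intervals, so $\partial_{\mathbf e}v_q=w$ by uniqueness. In particular, it belongs to $\cA$. By \eqref{e:dq}, on each compact set and for large $\tau$,
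\begin{equation}\label{e:slow}
 \left|t'e^\tau\cF(h_q)+e^{\tau/2}(y'\cdot Dh_q-x'\cdot\theta)\right|\leq Ce^{\tau/4}\,.
\end{equation}
Write $V_q=\{x=By\}$. Since $\cF(h_q)\to\cF(h_{V_q})<0$, dividing by $e^\tau$ gives $t'=0$. Dividing by $e^{\tau/2}$ then gives $\theta\cdot(By'-x')=0$ for all $\theta$. This proves (2).

Finally, take $q=p$, so that $t'=0$ and $x'=0$. Then \eqref{e:slow} gives $\tau\,y'\cdot Dh_p\to0$ on compact sets. Let $u$ be the graph function over $\cC_{V_p}$. It is $O(1/\tau)$ in $C^1$ on compact sets by Corollary \ref{c:rate}, so
\[
 h_p(\theta,y)=\max_{\theta'}\ \big(\rho+u(\theta',y)\big)\,\theta'\cdot\theta=\rho+u(\theta,y)+O(\tau^{-2})\,.
\]
Hence $\tau(h_p-\rho)$ converges to the polynomial in \eqref{e:normal}, and the derivative of that polynomial in the direction $y'$ is zero. So $y_1'=\dots=y_j'=0$, which is (3).
\end{proof}

\subsection{Proof of Theorem \ref{t:general}}

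Let $p\in\cZ_k$, and let $\Phi$ be given by Theorem \ref{t:Phi}. Suppose that $N\subset\RR^{n+2}$ is a subspace containing $\ker d\Phi_p$. Then there is a linear map $G:E\to N^\perp$ so that $G\circ d\Phi_p$ is the orthogonal projection to $N^\perp$. The map $G\circ\Phi$ is a submersion near $p$, and it vanishes on $\cZ_k$ there.

\begin{proof}[Proof of (3)]
Take $N$ to be the $(k-j)$-plane in part (3) of Theorem \ref{t:Phi}. The zero set of $G\circ\Phi$ near $p$ is the required submanifold.
\end{proof}

\begin{proof}[Proof of (1)]
We glue the local equations. For $q\in\cZ_k$, let $\pi_q$ be the orthogonal projection to $(V_q\times\{0\})^\perp$. It is continuous in $q$ by Corollary \ref{c:rate}. Fix a small dimensional constant $\eps>0$. Taking $N=V_p\times\{0\}$ above, we get an open neighborhood $U_p$ of each $p\in\cZ_k$ and a smooth map $F_p:U_p\to\RR^{n+2}$ so that
\[
 F_p(q)=0\,,\qquad|(dF_p)_q-\pi_q|<\eps\,,\qquad|\pi_p-\pi_q|<\eps\qquad\text{for }q\in\cZ_k\cap U_p\,.
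\]
Let $\phi_i$ be a locally finite partition of unity on $\bigcup U_p$, with $\phi_i$ supported in $U_{p_i}$. Set $F=\sum\phi_iF_{p_i}$ and $\pi=\sum\phi_i\pi_{p_i}$. At each $q\in\cZ_k$ we have $F=0$ and $dF=\sum\phi_i\,dF_{p_i}$. So both $dF$ and $\pi$ are within $\eps$ of $\pi_q$ there.

On a neighborhood of $\cZ_k$, the spectral projection $\tilde\pi$ of the symmetric matrix $\pi$ for the eigenvalues above $\frac12$ is therefore smooth and has rank $n+2-k$. Its image is a vector bundle, and $\tilde\pi F$ is a section of it. On $\cZ_k$ this section vanishes, and its derivative $\tilde\pi\,dF$ maps onto the fiber. The set of transverse zeros of $\tilde\pi F$ is thus a smooth embedded $k$-dimensional submanifold containing $\cZ_k$. Its tangent plane at $q\in\cZ_k$ is close to $V_q\times\{0\}$, so near $q$ it is a graph over that plane.
\end{proof}

\begin{proof}[Proof of (2)]
Countably many of the sets $S$ cover $\cZ_k$, so it suffices to treat one of them. For $0\leq i\leq k$, put
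\[
 S^i=\{q\in S\,:\,\dim\ker d\Phi_q=i\}\,.
\]
Given $q_0\in S^i$, choose $n+2-i$ components of $\Phi$ whose differentials at $q_0$ are independent. Near $q_0$, their common zero set $\Gamma$ is a smooth $i$-dimensional submanifold that contains the nearby points of $S$. At any $q\in S^i\cap\Gamma$ we have $\ker d\Phi_q\subset T_q\Gamma$, and the two spaces have the same dimension. So
\[
 T_q\Gamma=\ker d\Phi_q\subset\RR^{n+1}\times\{0\}\,.
\]
In other words, every point of $S^i\cap\Gamma$ is a critical point of the smooth function $t|_\Gamma$.

By the refined Sard theorem, 3.4.3 in \cite{F}, the critical values of a $C^l$ function on a manifold of dimension $i\geq1$ have zero $\frac il$-dimensional Hausdorff measure. Since $l$ is arbitrary, $t(S^i\cap\Gamma)$ has dimension zero. If $i=0$, this set is countable. Countably many such $\Gamma$ cover each $S^i$, and (2) follows.
\end{proof}

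\subsection{Proofs of the remaining results}

We use two facts from section 4 of \cite{CM2}. Each point of $\cZ_0$ is isolated in $\cS$, so $\cZ_0$ is a countable embedded $0$-dimensional submanifold. For a flow as in Theorem \ref{t:main}, the sets $\cS$ and $\cZ_{n-1}$ are compact.

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $\Gamma_0=\cZ_0$, and for $k\geq1$ take $\Gamma_k$ from part (1) of Theorem \ref{t:general}. Since $\cZ_{n-1}$ is compact, we can replace $\Gamma_{n-1}$ by a compact smooth domain in it that contains $\cZ_{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:times}]
The set of singular times is compact and is the union of the sets $t(\cZ_k)$. So (A) follows from part (2) of Theorem \ref{t:general}. A connected subset of $\cS$ projects to an interval of dimension zero, which is a point. This gives (B).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:convex}]
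A mean convex flow has only cylindrical singularities. By \cite{CM3}, the critical points of the arrival time are exactly the points where the flow is singular. So its critical values are the singular times.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:manifold}]
The case $k=0$ is trivial. For $k\geq1$, invariance of domain shows that the manifold is an open subset of the smooth submanifold in part (1) of Theorem \ref{t:general}. Time is constant on it by part (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:surfaces}]
By unit-regularity, no tangent flow at a singular point is a plane. In particular, none is static or quasi-static. A nonflat smooth embedded shrinker in $\RR^3$ that splits off a line is the round cylinder, by \cite{AL}. So at the points of $\cS\setminus\cZ_1$ no tangent flow splits off a line. By White's stratification theorem, \cite{W1}, these points form a set of parabolic Hausdorff dimension zero, so their times have dimension zero. Part (2) of Theorem \ref{t:general} covers $\cZ_1$.
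\end{proof}

\end{document}
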